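\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=magenta]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\s}{\mathbf{s}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\pit}{\pi_{\mathrm t}}
\newcommand{\pib}{\pi_{\mathrm b}}
\newcommand{\topic}[1]{\smallskip\noindent{\it #1}}

\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
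\newtheorem{cor}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\title[Rigidity of GIETs in every genus]{Rigidity and optimal regularity of conjugacies of generalized interval exchange transformations in every genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that almost every interval exchange transformation $T_0$, of any genus $g$, is rigid. If a generalized interval exchange transformation of class $\cC^{2+\beta}$, $0<\beta\le 1$, has vanishing boundary and is topologically conjugate to $T_0$, then the conjugacy is of class $\cC^{1+\alpha}$ for every $\alpha<\min\{\beta,\theta_g,1-\theta_2\}$, where the $\theta_j$ are the Kontsevich--Zorich exponents. This threshold cannot be raised. The result proves the rigidity conjecture of Marmi, Moussa and Yoccoz, which Ghazouani and Ulcigrai established in genus two. The main step also shows that, for almost every rotation number, an affine interval exchange whose log-slope vector has any positive Lyapunov exponent has wandering intervals of full measure.
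\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{Linearization of GIETs and rigidity}
A generalized interval exchange transformation (GIET) is a bijection of an interval made of finitely many increasing diffeomorphisms. GIETs play for flows on surfaces the role that circle diffeomorphisms play for flows on the torus, and their linear models are the standard interval exchange transformations (IETs). Herman \cite{He} proved that, for almost every rotation number, the topological conjugacy between a smooth circle diffeomorphism and a rotation is differentiable. Marmi, Moussa and Yoccoz \cite[\S1.2, Problem 2]{MMY12} conjectured the analogue in every genus: for almost every IET $T_0$, a $\cC^4$ GIET which is topologically conjugate to $T_0$, and whose \emph{boundary} vanishes, is $\cC^1$-conjugate to $T_0$.

Ghazouani and Ulcigrai proved this for $\cC^3$ maps with $d=4$ or $d=5$ intervals \cite{GU1}. They then showed that the conjugacy is $\cC^{1+\alpha}$ for some unspecified $\alpha>0$ \cite{GU2}. They left open the case of genus at least three, and the best value of $\alpha$. We address both questions here.

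\subsection{Rigidity in any genus}
Let $g$ be the genus of an irreducible IET, and let $1=\theta_1>\theta_2>\dots>\theta_g>0$ be the Kontsevich--Zorich exponents of its Rauzy class. For $0<\beta\le1$ set
\[
\alpha_*(\beta):=\min\{\beta,\ \theta_g,\ 1-\theta_2\},
\]
with the convention $\theta_2=0$ if $g=1$. Class $\cC^{2+\beta}$ means that the second derivative of each branch is $\beta$-H\"older, so $\cC^3$ maps are covered by $\beta=1$.

\begin{thma}[Rigidity in any genus]
Let $d\ge2$. For Lebesgue almost every irreducible IET $T_0$ on $d$ intervals the following holds. Let $0<\beta\le1$, and let $T$ be a GIET of class $\cC^{2+\beta}$ with vanishing boundary which is topologically conjugate to $T_0$. Then the conjugacy is a diffeomorphism of class $\cC^{1+\alpha}$ for every $\alpha<\alpha_*(\beta)$.
\end{thma}

The boundary is an invariant of $\cC^1$-conjugacy which vanishes for IETs, so the assumption on it is necessary. For $g=1$ the threshold is $\beta$, as it is for circle diffeomorphisms with typical rotation number \cite{KT}.

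\topic{Optimal regularity.} The threshold is sharp in every genus and for every $\beta$.

\begin{thmb}[Optimality of the exponent]
For almost every irreducible IET $T_0$ the following hold.
\begin{itemize}
\item[(i)] For each $0<\beta\le 1$ there is a $\cC^{2+\beta}$ GIET with vanishing boundary, topologically conjugate to $T_0$, whose conjugacy is not $\cC^{1+\alpha}$ for any $\alpha\in(\alpha_*(\beta),1]$.
\item[(ii)] If $g\ge2$, there is an affine GIET with vanishing boundary, topologically conjugate to $T_0$, whose conjugacy is not $\cC^{1+\theta_g}$.
\end{itemize}
\end{thmb}

Thus the endpoint $\alpha=\alpha_*(\beta)$ fails when $g\geq2$ and $\alpha_*(\beta)=\theta_g$. We do not decide the endpoint in the other cases. In genus two, $\theta_2=1/3$ if the suspension has a double zero and $\theta_2=1/2$ if it has two simple zeros \cite{Ba}. Theorems A and B then give a complete answer.

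\begin{cor}[The exponent in genus two]
For almost every IET $T_0$ of genus two, consider the $\cC^3$ GIETs with vanishing boundary which are topologically conjugate to $T_0$. All their conjugacies are $\cC^{1+\alpha}$ if and only if $\alpha<1/3$ (double zero), respectively $\alpha<1/2$ (simple zeros).
\end{cor}

\subsection{Maxima of Birkhoff sums and wandering intervals}
The restriction to genus two in \cite{GU1,GU2} has a single source. Regard a vector $w\in\R^d$ as a function which is constant on each interval of $T_0$, and let $S_kw$, $k\in\Z$, be its Birkhoff sums. Marmi, Moussa and Yoccoz \cite{MMY10} described the maxima of these sums when the Lyapunov exponent of $w$ is $\theta_2$, and deduced the existence of wandering intervals. The exponents $\theta_3,\dots,\theta_g$ were not covered. The next result treats all of them.

\begin{thmc}[Birkhoff sums are large off one orbit]
For almost every irreducible IET $T_0$ the following holds. Let $w\in\R^d$ have Lyapunov exponent $\theta>0$. Then the points $x$ for which there exist $\theta'<\theta$ and $C>0$ with
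\begin{equation}\label{eq:low}
S_kw(x)\le C(1+|k|)^{\theta'}\qquad\text{for all }k\in\Z
\end{equation}
all belong to a single orbit of $T_0$.
\end{thmc}

\begin{cor}[Wandering intervals]\label{cor:wandering}
For almost every $T_0$, let $T$ be an affine GIET semi-conjugate to $T_0$ whose log-slope vector has a positive Lyapunov exponent. Then the semi-conjugacy is locally constant on an open set of full Lebesgue measure. In particular $T$ has wandering intervals.
\end{cor}

The existence of wandering intervals in this generality was conjectured in \cite{GU1}. For log-slope vectors of non-positive exponent there are none \cite{TU}.

\subsection{On the proof strategy, tools and related results}
The general plan is that of \cite{GU1}. Up to a small error, the Birkhoff sums of $\log DT$ are those of a vector $w$ in the unstable space. One shows that $w=0$, deduces a priori bounds, and proves that the non-linearity decays. The vector $w$ comes from the correction procedure of \cite{MMY05}. We give all these steps, since we work below $\cC^3$ and need sharp rates.

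\topic{New combinatorial tools.} The argument of \cite{MMY10} separates competing maxima of Birkhoff sums by varying a real parameter. We show instead that at a positive proportion of scales all near-maxima lie inside copies of one word. The difference between two competing maxima is then an \emph{integer} linear form in $w$, and such forms cannot be small. The required words come from Dehn twists in several disjoint cylinders; the existence of such cylinders goes back to Forni \cite{Fo}. To bound integer forms from below, we represent Rauzy--Veech induction by a random walk, using the regeneration idea of \cite{La,Ko}, and apply a theorem of Guivarc'h. For self-similar IETs, the extremal points of Birkhoff sums were studied in \cite{BHM,CGM}.

\topic{New analytic tools.} The derivative of $\log DT$, read in the linear coordinate, contains the unknown derivative of the conjugacy as a factor. The linear theory \cite{MY,FK} therefore gains no regularity by itself. Proposition~\ref{prop:gain} provides a gain, from $\alpha$ to almost $2\alpha-\alpha^2$, which can be iterated up to $\alpha_*(\beta)$.

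\topic{Related results.} Berk and Trujillo \cite{BT} prove $\cC^1$-rigidity between GIETs of zero mean non-linearity, assuming convergence of renormalisation to affine maps. Local conjugacy classes are described in \cite{Gh} for periodic type and in \cite{GGY} for analytic maps of bounded type. H\"older exponents of conjugacies between affine GIETs and self-similar IETs are determined in \cite{BFKT}; see also \cite{Co}.

\section{Background material}

We refer to \cite{Yo} for the standard facts on IETs recalled here. The norms $|v|$ of a vector and $\|B\|$ of a matrix are the sums of the absolute values of the entries, and $B^\dagger$ is the transpose. For a function, $\|f\|$ is the supremum norm.

\subsection{Generalized interval exchange transformations}
Let $\cA$ be an alphabet with $d$ letters. A GIET $T$ is a bijection of $[0,1)$ whose restriction to each interval of a partition $(I^a)_{a\in\cA}$ into right-open intervals extends to an increasing diffeomorphism between the closures. The orders of the $I^a$ (top row) and of their images (bottom row) form a pair $\pi=(\pit,\pib)$, always assumed irreducible. The \emph{itinerary} of $x$ is the sequence of letters of the intervals containing $T^kx$, $k\in\Z$. Birkhoff sums are defined by $S_0f=0$ and $S_{k+1}f=S_kf+f\circ T^k$ for all $k\in\Z$.

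The IET $T_{\pi,\lambda}$ with length vector $\lambda$ acts on $[0,|\lambda|)$ and translates $I^a$ by
\[
(\Omega_\pi\lambda)_a=\sum_{\pib(b)<\pib(a)}\lambda_b-\sum_{\pit(b)<\pit(a)}\lambda_b .
\]
The matrix $\Omega_\pi$ is antisymmetric. Its image $H_\pi$ has dimension $2g$, contains positive vectors, and carries the symplectic form $\varpi(v,\Omega_\pi u)=\ip vu$.

\topic{Conjugacies.} A topological conjugacy is an increasing homeomorphism $h$ which maps the intervals of $T$ to those of $T_0$ and satisfies $h\circ T=T_0\circ h$. We write $\bar h=h^{-1}$. Almost every $T_0$ satisfies the Keane condition and is uniquely ergodic. We assume this throughout, so $h$ is unique.

\topic{Boundary.} Let $f$ be piecewise continuous, meaning that it extends continuously to the closure of each $I^a$, and extend it by zero outside $[0,1)$. The endpoints of the $I^a$ fall into classes, one for each marked point of the suspension. The vector $\partial f$ records the sum of the jumps of $f$ over each class. The boundary of $T$ is $\partial\log DT$. We use the following facts from \cite[\S3]{MMY12}.
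\begin{itemize}
\item[(B1)] If $\psi$ is continuous on $[0,1]$, then $\partial(\psi\circ T_0-\psi)=0$.
\item[(B2)] If $f$ is piecewise $\cC^1$, the entries of $\partial f$ add up to $-\int Df$.
\item[(B3)] On $\R^\cA$, the kernel of $\partial$ is $H_\pi$ and its image consists of the vectors with zero sum.
\item[(B4)] The special Birkhoff sums of $f$ (see below) have the same boundary as $f$, up to a permutation of the entries.
\item[(GH)] If $f$ is piecewise continuous and its Birkhoff sums over $T_0$ are uniformly bounded, then $f=\psi\circ T_0-\psi$ with $\psi$ continuous on $[0,1]$.
\end{itemize}

\subsection{Renormalisation}
A step of Rauzy--Veech induction compares the last intervals of the two rows and removes the shorter one. The letter $a$ of the longer one is the \emph{winner} and the other letter $b$ is the \emph{loser}. The step is recorded by an arrow of the Rauzy diagram, and by the substitution which fixes all letters except $b$ and sends $b$ to $ba$ (top winner) or to $ab$ (bottom winner). A path $\omega$ from $\pi$ to $\pi'$ thus defines a substitution $\sigma_\omega$, with $\sigma_{\omega\omega'}=\sigma_\omega\circ\sigma_{\omega'}$.

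Write $[W]\in\Z^\cA$ for the vector counting the letters of a word $W$. Let $B_\omega$ be the matrix with rows $[\sigma_\omega(a)]$. Then $B_\omega\Omega_\pi B_\omega^\dagger=\Omega_{\pi'}$, so $B_\omega:H_\pi\to H_{\pi'}$ is symplectic. If $\lambda=B_\omega^\dagger\lambda'$, then $T_{\pi',\lambda'}$ is a first return map of $T_{\pi,\lambda}$, and the itineraries of $T_{\pi,\lambda}$ are the shifts of the images under $\sigma_\omega$ of those of $T_{\pi',\lambda'}$. This remains true if some entries of $\lambda'$ vanish.

Rauzy diagrams are strongly connected. Each contains a \emph{standard} vertex, at which the last letter of each row is the first of the other. An IET with rationally independent lengths satisfies the Keane condition. For a Keane IET, all orbits are dense, the inducing intervals shrink to $0$, and every letter wins infinitely often.

\topic{Pure cycles.} Starting at $\pi'$, let the last letter $a$ of one row win repeatedly. Each letter which follows $a$ in the other row loses once, and we are back at $\pi'$. We call this loop $\ell$ a \emph{pure cycle}. The indicator vector of its losers is $\pm\Omega_{\pi'}\e_a$. Hence, for a path $\omega$ from $\pi$ to $\pi'$,
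\begin{equation}\label{eq:twist}
B_{\omega\ell^N}v=B_\omega\big(v\pm N\ip vc\,\Omega_\pi c\big),\qquad c=B_\omega^\dagger\e_a .
\end{equation}

\topic{Towers and special Birkhoff sums.} An \emph{acceleration} is a decomposition of the path of $T_0$ into finite paths, with matrices $A_0,A_1,\dots$. Put $A(m,n)=A_{n-1}\cdots A_m$. The induced map $T_0^{(n)}$ exchanges subintervals $I_n^a$ of an interval $I_n$, with return times $r_n^a$. The intervals $T_0^kI_n^a$, $0\le k<r_n^a$, are the \emph{floors} of the \emph{tower} $a$ of level $n$, and the floors of level $n$ partition $[0,1)$. The special Birkhoff sum $f_n$ equals $S_{r_n^a}f$ on $I_n^a$. For $w\in\R^\cA$ we have $w_n=A(0,n)w$. We write $\osc_n(f)$ for the largest oscillation of $f_n$ on one of the $I_n^a$.

\topic{Lyapunov exponents.} Let $B_n$ be the matrix of the first $n$ steps of the induction. For almost every $(\pi,\lambda)$, each $w\ne0$ has an exponent $\lim\log|B_nw|/\log\|B_n\|$. The exponents on $H_\pi$ are $\pm\theta_1,\dots,\pm\theta_g$, and they are non-zero and simple \cite{Fo,AV}. Those on $\R^\cA/H_\pi$ vanish. For $2\le i\le g$, let $F_i(\lambda)\subset H_\pi$ be the subspace of vectors of exponent at most $\theta_i$. It has codimension $i-1$, its symplectic orthogonal is isotropic, and $F_i(B_\omega^\dagger\lambda')=B_\omega^{-1}F_i(\lambda')$.

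\subsection{Random products of matrices}
Let $\mu$ be a probability measure on $\Sp(2g,\R)$ with $\int\|B\|^td\mu<\infty$ for some $t>0$, whose support generates a Zariski dense semigroup. Since the group is connected and split, this semigroup acts strongly irreducibly and proximally in every irreducible representation. We use two results from \cite{BQ}.
\begin{itemize}
\item[(P1)] (Guivarc'h; \cite[Theorem 14.1]{BQ}.) Let $\nu$ be the $\mu$-stationary measure on the projective space of an irreducible representation. There are $C,\kappa>0$ such that $\nu\{[x]:|l(x)|\le\eps\|l\|\|x\|\}\le C\eps^\kappa$ for all linear forms $l\neq0$ and all $\eps>0$.
\item[(P2)] (\cite[Chapter 13]{BQ}.) Let $s_1\ge\dots\ge s_g\ge1$ be the first singular values of a product of $n$ independent matrices of law $\mu$, and let $L_j$ be the Lyapunov exponents. Then $\big((\log s_j-nL_j)/\sqrt n\big)_{j\le g}$ converges in law to a non-degenerate centred Gaussian on $\R^g$.
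\end{itemize}

\section{The Diophantine-like condition}

\subsection{Rauzy--Veech induction as a random walk}
Fix a standard vertex $\pi_*$ and put $H=H_{\pi_*}$. We use the inducing scheme of Avila, Gou\"ezel and Yoccoz \cite[\S4]{AGY}. There is a loop $\omega_*$ at $\pi_*$, with positive matrix and no self-overlap, which has the following property. Let $\Delta_*$ be the simplex of normalised length vectors whose path begins with $\omega_*$, and let $\m$ be normalised Lebesgue measure on it. Let $\mathcal P$ be the set of first return loops to $\Delta_*$; each of them begins with $\omega_*$. Write $\hat\omega(\lambda)=B_\omega^\dagger\lambda/|B_\omega^\dagger\lambda|$. Then the sets $\hat\omega\Delta_*$, $\omega\in\mathcal P$, partition $\Delta_*$ up to a null set, and
\begin{equation}\label{eq:tails}
\sum_{\omega\in\mathcal P}\m(\hat\omega\Delta_*)\|B_\omega\|^t<\infty\qquad\text{for some }t>0 .
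\end{equation}
The loops at $\pi_*$ beginning with $\omega_*$ are exactly the concatenations of elements of $\mathcal P$.

\begin{lemma}[Regeneration]\label{lem:regen}
There is a probability measure $\mu$ on the loops beginning with $\omega_*$, giving positive mass to each, with the following properties. First, $\sum\mu(\omega)\|B_\omega\|^t<\infty$ for some $t>0$. Second, if $\omega_1,\omega_2,\dots$ are independent of law $\mu$, then the length vector with path $\omega_1\omega_2\cdots$ has law $\m$.
\end{lemma}

\begin{proof}
In the Hilbert metric of the positive cone, $\Delta_*$ has finite diameter $D$, and all $\hat\omega$, $\omega\in\mathcal P$, contract by a fixed factor $\rho<1$. The Jacobian of $\hat\omega$ is $|B_\omega^\dagger\lambda|^{-d}$, whose logarithm is $d$-Lipschitz. Let $\mathcal D(K)$ be the set of probability densities for $\m$ whose logarithm is $K$-Lipschitz. They take values in $[e^{-KD},e^{KD}]$. Fix $K$ with $K':=\rho K+d<K$. For $u\in\mathcal D(K)$,
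\[
u\,\m=\sum_{\omega\in\mathcal P}p_u(\omega)\,\hat\omega_*(u_\omega\m),\qquad p_u(\omega)=\int_{\hat\omega\Delta_*}u\,d\m,\qquad u_\omega\in\mathcal D(K').
\]
Choose $\xi>0$ with $K'\le K(1-\xi e^{KD})$. Then $u_\omega=\xi+(1-\xi)u'_\omega$ with $u_\omega'\in\mathcal D(K)$. Start from $u_1=1$, keep the constant terms, and decompose the densities $u'_\omega$ again. This gives
\[
\m=\sum_\omega\mu(\omega)\,\hat\omega_*\m,\qquad \mu(\omega^1\cdots\omega^n)=\xi(1-\xi)^{n-1}\prod_{j=1}^np_{u_j}(\omega^j),
\]
where $\omega^j\in\mathcal P$ and $u_{j+1}=(u_j)'_{\omega^j}$. Iterating this identity gives the second property, because the maps $\hat\omega$ contract uniformly. By \eqref{eq:tails} and dominated convergence, for small $t$ and all $u\in\mathcal D(K)$,
\[
\sum_{\mathcal P}p_u(\omega)\|B_\omega\|^t\le1+e^{KD}\sum_{\mathcal P}\m(\hat\omega\Delta_*)(\|B_\omega\|^t-1)\le1+\xi .
\]
Since $(1-\xi)(1+\xi)<1$, the first property follows.
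\end{proof}

The next lemma is a weak form of the results of \cite{AMY,GR}. We include a short proof which applies to every Rauzy class.

\begin{lemma}[Zariski density]\label{lem:zariski}
The matrices $B_\omega|_H$, for loops $\omega$ beginning with $\omega_*$, form a Zariski dense semigroup in $\Sp(H)$.
\end{lemma}

\begin{proof}
The Zariski closure $\mathcal G$ is a group, so it contains the matrices of all loops at $\pi_*$. Write $\Omega=\Omega_{\pi_*}$. Let $\mathcal S$ be the closed cone of those $u\in\R^\cA$ for which $\mathcal G$ contains the transvections $v\mapsto v+t\ip vu\Omega u$, $t\in\R$. Conjugating one transvection by another shows that
\begin{equation}\label{eq:S}
u,u'\in\mathcal S,\quad\ip{\Omega u'}u\ne0\quad\Longrightarrow\quad u'+\R u\subset\mathcal S .
\end{equation}
Let $\omega$ be a path from $\pi_*$, put $u_a=B_\omega^\dagger\e_a$, and consider a next arrow with winner $a$ and loser $b$. Let $\ell$ be the corresponding pure cycle and $\omega'$ a path back to $\pi_*$. Then $B_\omega^{-1}B_{\omega\ell}=B_{\omega\omega'}^{-1}B_{\omega\ell\omega'}\in\mathcal G$, so $u_a\in\mathcal S$ by \eqref{eq:twist}. The arrow replaces $u_b$ by $u_b+u_a$, and $\ip{\Omega u_b}{u_a}=\pm1$. By \eqref{eq:S}, it does not change whether $u_b$ lies in $\mathcal S$. Following a path in which every letter wins, we conclude that $\e_a\in\mathcal S$ for all $a$.

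Since $\pi_*$ is standard, one basis vector pairs non-trivially with all the others. Start from it and add the other basis vectors one at a time. By \eqref{eq:S} and closedness we get $\mathcal S=\R^\cA$. Transvections generate $\Sp(H)$.
\end{proof}

\subsection{The condition and its full measure}

\begin{definition}\label{def:regular}
A uniquely ergodic Keane IET $T_0$ is \emph{regular} if it has an acceleration with positive matrices $A_n$ such that, for some $\chi>0$ and with $q_n:=e^{\chi n}$, the following hold.
\begin{itemize}
\item[(G)] \emph{Growth:} $\|A_n\|=q_n^{o(1)}$ and $\|A(0,n)\|=q_n^{1+o(1)}$.
\item[(O)] \emph{Splitting:} $H_\pi$ has a basis $(w^\theta)$, indexed by $\theta\in\{\pm\theta_1,\dots,\pm\theta_g\}$, and a complement $E^c$. They satisfy $|A(0,n)w^\theta|=q_n^{\theta+o(1)}$, and $|A(0,n)v|=q_n^{o(1)}|v|$ uniformly for $v\in E^c$. The projections onto the summands of the image of this splitting under $A(0,n)$ have norm $q_n^{o(1)}$.
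\item[(R)] \emph{Recurrence:} let $P_n^s$ and $P_n^u$ be the sums of these projections over $\theta<0$ and over $\theta>0$. For some $K_0$, the integers $n$ such that
\[
\|A(n,n+2)\|+\sum_{m<n}\|A(m+1,n)P^s_{m+1}\|\|A_m\|+\sum_{m\ge n}\|A(n,m+1)^{-1}P^u_{m+1}\|\|A_m\|\le K_0
\]
have positive lower density. We call them \emph{recurrence times}.
\end{itemize}
\end{definition}

Conditions of this kind were introduced in \cite{GU1}.

\begin{lemma}\label{lem:full}
Almost every irreducible IET is regular.
\end{lemma}

\begin{proof}
Let $(\omega_n)_{n\in\Z}$ be independent of law $\mu$, and put $\tilde A_n=B_{\omega_n}$. Let $\lambda_n\in\Delta_*$ have path $\omega_n\omega_{n+1}\cdots$. By Oseledets' theorem, the cocycle $(\tilde A_n)$ almost surely satisfies (G) and (O), with $\chi$ its top exponent. The expression in (R), with sums extended over $m\in\Z$, is almost surely finite and is stationary in $n$. By the ergodic theorem it is at most some $K_0$ on a set of positive density.

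The path of almost every $T_0$ begins with a path with positive matrix $A_0$ leading to $\{\pi_*\}\times\Delta_*$, and the induction is non-singular. By Lemma~\ref{lem:regen} and Fubini's theorem, we may assume that the rest of the path is $\omega_1\omega_2\cdots$ for a typical sequence $(\omega_n)_{n\in\Z}$. Take $A_n=\tilde A_n$ for $n\ge1$, and pull the splitting back by $A_0$. The first step affects neither (G) nor (O), and its contribution to (R) tends to zero.
\end{proof}

From now on $T_0$ is regular, with the acceleration just constructed. Any further almost sure property of $(\omega_n)$ may be assumed for almost every $T_0$ in the same way. Positivity gives $\|A(0,n-1)\|\le r_n^a\le\|A(0,n)\|$ and $|I_n^a|\ge|I_{n+1}|$. Since $\sum_ar_n^a|I_n^a|=1$, we get
\begin{equation}\label{eq:sizes}
r_n^a=q_n^{1+o(1)},\qquad|I_n^a|=q_n^{-1+o(1)} .
\end{equation}

\subsection{Consequences for Birkhoff sums}
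Both lemmas below follow \cite{MMY05}. Their constants do not depend on $f$.

\begin{lemma}[Time decomposition]\label{lem:time}
Suppose $\|f_n\|\le q_n^s$ for all $n\geq0$, and let $\eps>0$. If $s\ge0$, then $\|S_kf\|\le C_\eps|k|^{s+\eps}$. If $s<0$, then $|S_kf(x)|\le C_\eps q_n^{s+\eps}$ whenever $x$ and $T_0^kx$ lie in $I_n$.
\end{lemma}

\begin{proof}
Cut an orbit segment with endpoints in $I_n$ at its first and last visits to each $I_m$, $m\ge n$. This writes it as a concatenation of full passages through towers, with at most $2\|A_m\|$ passages of level $m$. Only levels with $\min_ar_m^a\le|k|$ occur. Sum the bounds, using (G) and \eqref{eq:sizes}.
\end{proof}

Let $v_n(f)\in\R^\cA$ be the vector of the averages of $f_n$ over the intervals $I_n^a$. Since $f_{n+1}$ is a sum of values of $f_n$,
\begin{equation}\label{eq:pseudo}
|v_{n+1}(f)-A_nv_n(f)|\le\|A_n\|\osc_n(f).
\end{equation}

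\begin{lemma}[Correction]\label{lem:corr}
Let $-\theta_g<s<1$. Suppose that $\|f\|\le1$ and $\osc_n(f)\le q_n^s$ for all $n$. If $s<0$, suppose also that $f$ is piecewise continuous with $\partial f=0$. For each $\theta>s$ among $\theta_1,\dots,\theta_g$, the coefficient of $w^\theta$ in $A(0,n)^{-1}v_n(f)$ converges, uniformly in $f$, to a number $\Lambda_\theta(f)$. For every $\eps>0$,
\[
\Big\|\Big(f-\sum_{\theta>s}\Lambda_\theta(f)w^\theta\Big)_n\Big\|\le C_\eps q_n^{s+\eps}.
\]
The functionals $\Lambda_\theta$ are bounded, and continuous in the supremum norm, on the set of such $f$. If $\int f=0$, then $\Lambda_1(f)=0$.
\end{lemma}

\begin{proof}
By \eqref{eq:pseudo}, (G) and (O), the coefficient of $w^\theta$ changes by at most $q_m^{s-\theta+o(1)}$ between times $m$ and $m+1$. If $\theta>s$, it converges, with error $q_n^{s-\theta+o(1)}$. If $\theta\le s$, it is at most $q_n^{s-\theta+o(1)}$. In both cases the contribution at level $n$ is at most $q_n^{s+o(1)}$.

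For $s\ge0$ the component in $E^c$ is treated in the same way, with $\theta=0$. For $s<0$, (B4) gives $|\partial v_n(f)|\le C\osc_n(f)$. By (B3), $v_n(f)$ is then within $Cq_n^s$ of the image of $H_\pi$, so its central component is at most $q_n^{s+o(1)}$. This proves the estimate. Boundedness and continuity follow from the uniform convergence.

Finally, $\int u=\int_{I_n}u_n$ for every $u$, so $\int u=0$ whenever $\|u_n\|$ grows with exponent less than $1$. Thus $E^c$ and the $w^\theta$ with $\theta<1$ have zero mean, which forces $\int w^1\neq0$. In the same way, $\int f=\Lambda_1(f)\int w^1$.
\end{proof}

\section{Maxima of Birkhoff sums}

\subsection{Outline of the proof}
In this section we prove Theorem C. If $\theta=1$, then $w$ has non-zero mean, so by unique ergodicity no point satisfies \eqref{eq:low}. Let $\theta=\theta_i$ with $2\le i\le g$. By Lemma~\ref{lem:time}, components of $w$ with smaller exponent do not affect \eqref{eq:low}. We may therefore assume $w=\pm w^{\theta_i}$.

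Let $E_n\subset H$ be the sum of the Oseledets lines of $\theta_1,\dots,\theta_i$ for $(\tilde A_m)$ at time $n$. It is isotropic and depends only on the past $(\omega_m)_{m<n}$. The vector $\lambda_n$ is independent of the past and has law $\m$. For $n\ge1$, the vector $w_n$ spans $E_n\cap F_i(\lambda_n)$.

In \S\ref{sec:nonres} we show that $w_n$ satisfies no approximate integer relation of small size. In \S\ref{sec:sync} we show that, at many levels, all points satisfying \eqref{eq:low} lie in copies of one word. Two such points then have a relative position at each of these levels. In \S\ref{sec:proofC} we show that a change of this position would produce a forbidden relation.

\subsection{Non-resonance}\label{sec:nonres}

\begin{lemma}\label{lem:angle}
There are $C,\kappa>0$ such that, for every isotropic $G\subset H$ of dimension $i-1$ and all $\eps>0$,
\[
\m\{\lambda:\text{some unit vector of $G$ is within $\eps$ of }F_i(\lambda)\}\le C\eps^\kappa .
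\]
In particular, at any vertex $\pi$, a given isotropic subspace of $H_\pi$ of dimension $i-1$ meets $F_i(\lambda)$ trivially for almost every $\lambda$.
\end{lemma}

\begin{proof}
The symplectic orthogonal $V(\lambda)$ of $F_i(\lambda)$ is isotropic of dimension $i-1$, and $V(\lambda_n)=\tilde A_n^{-1}V(\lambda_{n+1})$. So its law is stationary for the law of $\tilde A_n^{-1}|_H$. The Pl\"ucker vectors of isotropic subspaces span an irreducible representation of $\Sp(H)$, and (P1) applies by Lemmas~\ref{lem:regen} and~\ref{lem:zariski}.

For orthonormal bases $(x_j)$ of $G$ and $(y_k)$ of $V$, the number $\det(\varpi(x_j,y_k))$ is the value of a linear form $l_G$ at the unit Pl\"ucker vector of $V$. Completing $(x_j)$ to a symplectic basis shows that $l_G\ne0$ on this representation. By compactness, $\|l_G\|$ is bounded below. If a unit vector of $G$ is within $\eps$ of $F_i(\lambda)$, the determinant is $O(\eps)$, and (P1) gives the estimate. The last assertion follows by applying it after each of the countably many paths leading to $\Delta_*$.
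\end{proof}

\begin{lemma}[No small integer relations]\label{lem:dioph}
Almost surely, for every $\delta>0$ there is $c>0$ such that, for all large $n$,
\[
|\ip{w_n}z|\ge q_n^{-\delta}|w_n|\qquad\text{for all }z\in\Z_{\ge0}^\cA\text{ with }0<|z|\le q_n^c .
\]
\end{lemma}

\begin{proof}
The closed cones $\tilde A(m,n)(H\cap\R_{\ge0}^\cA)$ are non-trivial and decrease as $m\to-\infty$. Let $u$ be a unit vector in their intersection. Its preimages $u_m$ are non-negative and the matrices are positive. Hence all entries of $u$ are at least $1/\|\tilde A_{n-1}\|$, and $\|\tilde A(m+1,n)\|\,|u_m|\le1$. The last inequality shows that $u$ lies in the top Oseledets line, so $u\in E_n$.

Given $z$, the space $G=\{v\in E_n:\ip vz=0\}$ is therefore isotropic of dimension $i-1$, and it depends only on the past. For $v=w_n/|w_n|\in F_i(\lambda_n)$, the vector $v-\frac{\ip vz}{\ip uz}u$ lies in $G$ and is within $\|\tilde A_{n-1}\||\ip vz|$ of $v$. By Lemma~\ref{lem:angle}, the probability that $|\ip vz|<q_n^{-\delta}$ and $\|\tilde A_{n-1}\|\le q_n^{\delta/2}$ is $O(q_n^{-\kappa\delta/2})$. There are $O(q_n^{cd})$ vectors $z$. Take $c=\kappa\delta/(4d)$ and apply the Borel--Cantelli lemma and (G), for rational $\delta$.
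\end{proof}

\subsection{Synchronisation of the peaks}\label{sec:sync}

\begin{definition}
Consider an IET and a vector $v\in\R^\cA$. A point $x$ is an \emph{$(R,L)$-peak} if $S_kv(x)\le R|v|$ for all $|k|\le L$. The vector $v$ is \emph{$(R,L)$-synchronising} if there is a word $Z$ of length at most $L$ such that, in the itinerary of every $(R,L)$-peak, the position $0$ lies inside an occurrence of $Z$.
\end{definition}

This property is preserved when $L$ increases.

\begin{proposition}[Synchronisation]\label{prop:sync}
Let $2\le i\le g$, let $E\subset H$ be isotropic of dimension $i$, and let $R>0$. There are $L$ and a set of $\lambda\in\Delta_*$ of positive measure for which every non-zero $v\in E\cap F_i(\lambda)$ is $(R,L)$-synchronising for $T_{\pi_*,\lambda}$.
\end{proposition}

We construct these IETs in three stages. Twisting in $i$ disjoint cylinders makes the graph of the Birkhoff sums of any $v\in E$ nearly piecewise linear. We then arrange the linear pieces along a periodic word with a single summit. Finally we perturb the periodic IET so that all orbits follow this word. The first lemma finds cylinders in the Rauzy diagram.

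\begin{lemma}[Finding a cylinder]\label{lem:cyl}
Fix a vertex and $0\ne\lambda\in\Z_{\ge0}^\cA$. Let $\tau$ have rationally independent entries, with $\tau_a>0$ whenever $\lambda_a=0$. There are a path $\omega$ from this vertex and a pure cycle $\ell$ at its end such that:
\begin{itemize}
\item[(a)] $\lambda'=(B_\omega^\dagger)^{-1}\lambda$ is non-negative, is positive at the winner of $\ell$, and vanishes at its losers;
\item[(b)] $(B_\omega^\dagger)^{-1}(M\lambda+\tau)$ is positive for all large $M$.
\end{itemize}
\end{lemma}

\begin{proof}
Run the induction on $\lambda+\epsilon\tau$ with $\epsilon$ infinitesimal, that is, compare lengths lexicographically. There are no ties, and (b) holds for every initial segment of the path. Call a letter \emph{thick} if its integer part is positive. The sum of the integer parts decreases whenever a thick letter loses, so from some step on no thick letter loses.

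Suppose that no thick letter wins after this step either. Replace the lengths of the thick letters by generic positive numbers, and keep the $\tau$-parts of the others. This gives a Keane IET with the same path, in which some letter never wins. That is impossible, so a thick letter wins at some later step. It stays last in its row and cannot lose, so it keeps winning. The resulting pure cycle satisfies (a).
\end{proof}

We enlarge the alphabet by new symbols $1,\dots,i$, called \emph{ramps}. Given words $C_1,\dots,C_i$, the \emph{$N$-expansion} of a word is obtained by replacing each ramp $k$ with $C_k^N$.

\begin{lemma}[Simultaneous twists]\label{lem:multi}
There are paths $\Gamma_N$, $N\ge0$, from $\pi_*$ to a fixed vertex $\pi'$ and beginning with $\omega_*$, words $C_1,\dots,C_i$ over $\cA$, and words $(W_a)_{a\in\cA}$ over the enlarged alphabet, with the following properties. Put $c_k=[C_k]$, and let $\varphi_k(a)$ be the number of occurrences of the ramp $k$ in $W_a$.
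\begin{itemize}
\item[(a)] For every sequence $(b_j)_{j\in\Z}$, its image under $\sigma_{\Gamma_N}$ is a shift of the $N$-expansion of $\cdots W_{b_0}W_{b_1}\cdots$. Moreover
\[
B_{\Gamma_N}v=B_{\Gamma_0}v+N\sum_k\ip v{c_k}\varphi_k .
\]
\item[(b)] The $\varphi_k$ are a basis of an isotropic subspace $\Phi\subset H_{\pi'}$.
\item[(c)] The map $v\mapsto(\ip v{c_k})_k$ is an isomorphism from $E$ to $\R^i$.
\item[(d)] All the $W_a$ begin and end with the same ramp $k_0$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $\Omega=\Omega_{\pi_*}$.

\topic{Step 1: cylinders of a periodic IET.} Let $\lambda\in\Z_{>0}^\cA$. Lemma~\ref{lem:cyl} gives a path $\omega^0$ from $\pi_*$, a pure cycle $\ell_1$ with winner $a_1$, and a new integer vector. Set its entry $a_1$ to zero. If the result is non-zero, apply the lemma to it at the end of $\omega^0$, and continue. The sum of the entries decreases, so we stop with a finite list $\omega^0,\ell_1,\omega^1,\dots,\omega^{s-1},\ell_s$. Put $C_k=\sigma_{\omega^0\cdots\omega^{k-1}}(a_k)$.

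At stage $k$, the interval of $a_k$ lies at the right end and is fixed pointwise, because the losers of $\ell_k$ have length zero. Setting its length to zero simply removes it. Hence, up to cyclic permutation, the $C_k$ are exactly the itineraries over one period of the orbits of $T_{\pi_*,\lambda}$.

For $j<k$, the word $\sigma_{\omega^j\cdots\omega^{k-1}}(a_k)$ contains only letters of positive length at stage $j$, so it contains no loser of $\ell_j$. This has two consequences. First, $\ip{\Omega c_j}{c_k}=0$. Second, inserting powers of $\ell_1,\dots,\ell_{k-1}$ in the path does not change the word $C_k$ attached to $a_k$. By induction on $k$, the words of the path $\omega^0\ell_1^{N_1}\cdots\omega^{s-1}\ell_s^{N_s}$ are therefore obtained from those of $\omega^0\cdots\omega^{s-1}$ by inserting blocks $C_k^{N_k}$, in an arrangement which does not depend on the exponents.

\topic{Step 2: enough cylinders.} The span $\mathcal V(\lambda)$ of the $\Omega c_k$ is rational and isotropic. It contains $\Omega\lambda$, since $\lambda$ is a positive combination of the $c_k$. Choose $\lambda$ for which its dimension is maximal. If this dimension is less than $g$, there is $u\in\Z^\cA$ with $\Omega u\notin\mathcal V(\lambda)$ and $\ip{\Omega u}{c_k}=0$ for all $k$. For large $M$, the orbits of the midpoints of the unit intervals keep their itineraries under $T_{\pi_*,\lambda+u/M}$ for one period. They still close up, because $\ip{\Omega(\lambda+u/M)}{c_k}=0$. So $\mathcal V(M\lambda+u)$ contains $\mathcal V(\lambda)$ and $\Omega u$, a contradiction. Thus $\dim\mathcal V(\lambda)=g\ge i$.

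Select $i$ indices for which the $\Omega c_k$ are independent, and rename them $1,\dots,i$. Take $N_k=2N$ for these indices and $N_k=0$ for the others. Each inserted block is recorded by two consecutive ramps $kk$.

\topic{Step 3: the two ends of the path.} The conclusion of (c) holds for some isotropic subspace of dimension $i$, and $\Sp(H)$ acts transitively on these subspaces. By Lemma~\ref{lem:zariski}, it holds for $B_\omega E$ for some loop $\omega$ beginning with $\omega_*$. Put $\omega$ in front of our path and replace $C_k$ by $\sigma_\omega(C_k)$. This gives (c).

At the end of the path, append a path whose words all begin with a common word containing every letter. A long initial segment of the path of a Keane IET will do, since all its towers start by following the dense orbit of $0$. This defines $\Gamma_N$. Each $\sigma_{\Gamma_N}(a)$ is the $N$-expansion of a word $W_a'$, and all the $W_a'$ begin with $Pk_0k_0$ for a common word $P$ and ramp $k_0$. Define $W_a$ by $Pk_0W_a=W'_aPk_0$. Then (a) and (d) hold. Inserting one twist at a time and using \eqref{eq:twist}, we find $\varphi_k=\pm2B_{\Gamma_0}\Omega c_k$, which gives (b).
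\end{proof}

Identify $\s\in\R^i$ with $\sum s_k\varphi_k\in\Phi$. Give the ramp $k$ the weight $s_k$ and give ordinary letters the weight zero. Let $M_a(\s)$ be the largest weight of a prefix of $W_a$, the empty prefix and the whole word included. For a word $U$ over $\cA$, put $\varphi(U)=(\ip{\varphi_k}{[U]})_k\in\Z^i$.

\begin{lemma}[A periodic word with one summit]\label{lem:summit}
There is $\gamma\in\Z_{>0}^\cA$ such that $T_{\pi',\gamma}$ permutes its $p=|\gamma|$ unit intervals cyclically, with itinerary $(b_j)$, and such that the following holds. For $\s$ in $\Phi_0:=\{u\in\Phi:\ip u\gamma=0\}$, outside a finite non-empty family of hyperplanes of $\Phi_0$, the $p$-periodic sequence
\[
Y_j(\s)=\ip\s{\varphi(b_0\cdots b_{j-1})}+M_{b_j}(\s),\qquad j\geq0,
\]
attains its maximum at a single index modulo $p$.
\end{lemma}

\begin{proof}
Take a path $\omega$ with positive matrix from $\pi'$ to a standard vertex, and a pure cycle $\ell$ there, with top winner $a$. All other letters are losers of $\ell$. Put $U=\sigma_\omega(a)$, so that $\varphi(U)\neq0$. The vectors $\varphi(\sigma_\omega(b))$, $b\in\cA$, span $\R^i$, and $i\ge2$. So there is $b$ such that $V=\sigma_\omega(b)$ has $\varphi(V)$ not proportional to $\varphi(U)$. Let $\gamma=B_{\omega\ell^n}^\dagger\e_b$ with $n$ large. Then $T_{\pi',\gamma}$ is a single tower over a unit interval, with periodic itinerary $VU^n$.

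Let $\s\in\Phi_0$ satisfy $\ip\s{\varphi(U)}\ne0$ and $s_{k_0}\ne0$. If $j$ lies in a copy of $U$ whose two neighbours are copies of $U$, then shifting $j$ by the length of $U$ in a suitable direction increases $Y_j$. So, modulo $p$, all maximising indices lie in one fixed occurrence of $UVU$.

Let $j<j'$ be two such indices. Then $\ip\s z=0$, where $z\in\Z^i_{\geq0}$ counts the ramps between the end of a maximising prefix of $W_{b_j}$ and the end of one of $W_{b_{j'}}$. We have $z\ne0$ by Lemma~\ref{lem:multi}(d). Indeed, if $s_{k_0}>0$ the second prefix is not empty, and if $s_{k_0}<0$ the first is not the whole word. Thus $z$ belongs to a finite set of non-zero vectors which does not depend on $n$. Add $\varphi(U)$ and $\e_{k_0}$ to this set. For large $n$, none of its elements is proportional to $n\varphi(U)+\varphi(V)$, so each defines a hyperplane of $\Phi_0$.
\end{proof}

Let $\Theta$ be the open cone of vectors $\tau$ with
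\[
\sum_{\pit'(a)\le k}\tau_a>0\quad(1\le k<d),\qquad\sum_{\pib'(a)\le k}\tau_a<0\quad(1\le k\le d).
\]
By irreducibility it contains $\tau_a=\pib'(a)-\pit'(a)-\eps$ for small $\eps>0$.

\begin{lemma}[Tilting]\label{lem:tilt}
If $\tau\in\Theta$ is small enough, then in every itinerary of $T_{\pi',\gamma+\tau}$, either the positions $-p<j\le0$ or the positions $0\le j<p$ carry a full period of the itinerary of $T_{\pi',\gamma}$.
\end{lemma}

\begin{proof}
Let $t_a\ge0$ and $t'_a\le0$ be the sums of $\tau$ over the letters preceding $a$ in the top and bottom rows. If $[l_a,l'_a)$ is the interval of $a$ for $\gamma$, then its interval for $\gamma+\tau$ is $[l_a+t_a,\,l_a'+t_a+\tau_a)$. Write an orbit with itinerary $(a_j)$ as $x_j=m_j+y_j$, where $m_0$ is an integer nearest to $x_0$ and
\[
m_{j+1}=m_j+(\Omega_{\pi'}\gamma)_{a_j},\qquad y_{j+1}=y_j+t'_{a_j}-t_{a_j}\le y_j .
\]
For $|j|\le p$ and small $\tau$ we have $|y_j|<3/4$, hence $l_{a_j}\le m_j\le l'_{a_j}$. If $m_j=l'_{a_j}$, then $y_{j+1}<t'_{a_j}+\tau_{a_j}<0$. If $m_j=l_{a_j}$, then $y_j\ge0$. So the first equality at an index $j$ excludes the second at all indices $j'\ge j$.

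Therefore either $m_j<l'_{a_j}$ for all $-p<j\le0$, or $m_j>l_{a_j}$ for all $0\le j<p$. In the first case the intervals $[m_j,m_j+1)$ follow an orbit of $T_{\pi',\gamma}$ with letters $a_j$. In the second case the intervals $[m_j-1,m_j)$ do.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sync}]
\emph{The length vectors.} Apply Lemma~\ref{lem:cyl} at $\pi'$ to $\gamma$ and a vector $\tau\in\Theta$ with rationally independent entries. We get a path $\omega$ and a pure cycle $\ell$ with winner $a$. The vector $B_\omega^\dagger\e_a$ counts the letters of a periodic orbit of $T_{\pi',\gamma}$, so it equals $\gamma$. By Lemma~\ref{lem:cyl}(b), the open cone
\[
O=\{\lambda''>0:\ B_\omega^\dagger\lambda''\in\R\gamma+\Theta\}
\]
is not empty. For $\lambda''\in O$ put
\[
\lambda'(N)=B_{\omega\ell^N}^\dagger\lambda''=B_\omega^\dagger\lambda''+N\Big(\sum_{b\text{ loser of }\ell}\lambda_b''\Big)\gamma,\qquad\lambda(N)=B_{\Gamma_N}^\dagger\lambda'(N).
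\]
For large $N$, Lemma~\ref{lem:tilt} applies to a multiple of $\lambda'(N)$.

\topic{The Oseledets spaces.} Put $F=B_\omega^{-1}F_i(\lambda'')$. By \eqref{eq:twist}, with $\xi=\pm\Omega_{\pi'}\gamma$,
\begin{equation}\label{eq:FN}
F_i(\lambda'(N))=\{u\in H_{\pi'}:u+N\ip u\gamma\xi\in F\}.
\end{equation}
We have $\varpi(u,\xi)=\pm\ip u\gamma$. Since $\ip{\varphi_1}\gamma>0$ and $\Phi$ is isotropic, $\xi\notin\Phi$. For each hyperplane $G\subset\Phi_0$ excluded in Lemma~\ref{lem:summit}, the space $G\oplus\R\xi$ is isotropic of dimension $i-1$. By Lemma~\ref{lem:angle}, for almost every $\lambda''\in O$ all these spaces meet $F$ trivially. Fix such a $\lambda''$, and let $L_N=p\|B_{\Gamma_N}\|$.

We claim that, for all large $N$, every unit vector of $E\cap F_i(\lambda(N))$ is $(R,L_N)$-synchronising. Otherwise, along a subsequence, there are counterexamples $v_N$ converging to a unit vector $v\in E$. By Lemma~\ref{lem:multi},
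\[
u_N:=N^{-1}B_{\Gamma_N}v_N\longrightarrow\s:=\sum_k\ip v{c_k}\varphi_k\ne0 .
\]
Since $\xi\notin F$, \eqref{eq:FN} shows that $N\ip{u_N}\gamma$ is bounded. Hence $\s\in\Phi_0$, and $\s+t\xi\in F$ for some $t$. This last vector is non-zero, so $\s$ lies in none of the excluded hyperplanes. Thus $Y_j(\s)$ has a single maximising index $j_*$ modulo $p$, and all its other values are smaller by at least some $c>0$.

\topic{The peaks.} Let $x$ be an $(R,L_N)$-peak for $v_N$. Its itinerary is the $N$-expansion of a concatenation of words $W_b$, indexed by an itinerary of $T_{\pi',\lambda'(N)}$. By Lemma~\ref{lem:tilt}, the word containing the position $0$ belongs to a block of $p$ consecutive words $W_{b_j}$ forming a full period. Over the expansion of $W_{b_j}$, the maximum of $S_kv_N(x)$ equals
\[
N\,Y_j(\s)+o(N)+\text{a term independent of }j,
\]
where the error is uniform in $x$. If the position $0$ were in a word with $j\not\equiv j_*$, then $S_kv_N(x)\ge cN-o(N)>R$ for some $|k|\le L_N$. So the position $0$ lies in an occurrence of the $N$-expansion of $W_{b_{j_*}}$. This word does not depend on $x$, so $v_N$ is synchronising. The claim follows.

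By the claim, one value of $N$ works for a set of $\lambda''$ of positive measure. The normalised vectors $\lambda(N)$ then form a subset of $\Delta_*$ of positive measure.
\end{proof}

\subsection{Proof of Theorem C}\label{sec:proofC}
The quantity
\[
R_n=1+\sum_{m<n}\|\tilde A_m\|\,\big\|\tilde A(m,n)^{-1}|_{E_n}\big\|
\]
is almost surely finite, is stationary, and depends only on the past. Apply Proposition~\ref{prop:sync} conditionally on the past. For some $L$, the event that the non-zero vectors of $E_n\cap F_i(\lambda_n)$ are $(R_n,L)$-synchronising for $T_{\pi_*,\lambda_n}$ has positive probability. Call $n$ \emph{good} when this event occurs. By the ergodic theorem, the good times have a positive density. In particular, the ratio of consecutive good times tends to $1$.

Let $x$ and $y$ satisfy \eqref{eq:low}, with a common exponent $0<\theta'<\theta$. An initial segment of a tower of level $n$ is made of at most $\|A_m\|$ towers of each level $m<n$. So the sum of $w$ along it is at most $C+(R_n-1)|w_n|$. Let $x'\in I_n$ be the point at the base of the tower below $x$. For $|j|\le L$, the $j$-th Birkhoff sum of $w_n$ over $T_0^{(n)}$ at $x'$ is such a partial sum plus some $S_kw(x)$ with $|k|\le q_n^{1+o(1)}$. Since $|w_n|=q_n^{\theta+o(1)}$, it is at most $R_n|w_n|$ for large $n$. Thus $x'$ is an $(R_n,L)$-peak for $w_n$. The same holds for the point below $y$.

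At a large good time $n$, the orbits of $x$ and $y$ are therefore running through the same string of at most $L$ towers of level $n$. Let $t_n$ be the position of $y$ in this string minus the position of $x$. Then $|t_n|\le q_n^{1+o(1)}$. For all $k$ between $0$ and $t_n$, the points $T_0^kx$ and $T_0^{k-t_n}y$ lie in the same floor of level $n$. Hence $S_{t_n}w(x)=-S_{-t_n}w(y)$. Applying \eqref{eq:low} to both points gives the two-sided bound
\begin{equation}\label{eq:twosided}
|S_{t_n}w(x)|\le q_n^{\theta'+o(1)} .
\end{equation}

Let $n<n'$ be consecutive large good times, and suppose that $t_n\ne t_{n'}$. Both $T_0^{t_n}x$ and $T_0^{t_{n'}}x$ lie in the floor of level $n$ containing $y$. Sliding them down to the base does not change the Birkhoff sum of $w$ between them. Hence
\[
S_{t_{n'}}w(x)-S_{t_n}w(x)=\pm\ip{w_n}z,\qquad0\ne z\in\Z^\cA_{\ge0},\qquad|z|\le\frac{|t_{n'}-t_n|}{\min_ar_n^a}\le q_n^{o(1)} .
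\]
By \eqref{eq:twosided} and $n'/n\to1$, the left side is at most $q_n^{\theta'+o(1)}$ in absolute value. This contradicts Lemma~\ref{lem:dioph} with $\delta<\theta-\theta'$.

So $t_n$ is eventually equal to a constant $t$. The points $T_0^tx$ and $y$ then share floors of arbitrarily high level, and $y=T_0^tx$. \qed

\section{Regularity of the conjugacy}

\subsection{Outline of the proof}
Let $T_0$ be regular and satisfy Theorem C, and let $T$ be as in Theorem A. Put
\[
f=\log DT\circ\bar h,\qquad\eta=D\log DT .
\]
The non-linearity $\eta$ is piecewise $\beta$-H\"older. We have $\partial f=0$, and $\int\eta=0$ by (B2). The induced map $T^{(n)}$ of $T$ on $J_n=\bar h(I_n)$ exchanges the intervals $J_n^a=\bar h(I_n^a)$, and $f_n=\log DT^{(n)}\circ\bar h$.

We first use Theorem C to bound $f_n$ at recurrence times (\S\ref{sec:apriori}). This gives exponential decay of the non-linearity, and hence a $\cC^1$ conjugacy (\S\ref{sec:decay}). We then raise the regularity step by step (\S\ref{sec:holder}).

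\subsection{A priori bounds}\label{sec:apriori}
For any GIET and any $k\in\Z$ we have $\int DT^k=1$. By Markov's inequality and the Borel--Cantelli lemma,
\begin{equation}\label{eq:BC}
\text{for Lebesgue almost every }x,\qquad\log DT^k(x)\le2\log|k|\quad\text{for all large }|k| .
\end{equation}

\begin{proposition}\label{prop:apriori}
We have $\Lambda_\theta(f)=0$ for all $\theta>0$, and $\|f_n\|$ is bounded along the recurrence times.
\end{proposition}

\begin{proof}
The floors of a tower are disjoint, so $\osc_n(f)\le\int|\eta|$. Put $w=\sum_{\theta>0}\Lambda_\theta(f)w^\theta$. By Lemmas~\ref{lem:corr} and~\ref{lem:time} with $s=0$, we have $\|S_k(f-w)\|\le C_\eps|k|^\eps$ for all $\eps>0$. Suppose $w\ne0$. Since $\log DT^k=S_kf\circ h$, \eqref{eq:BC} shows that $h(x)$ satisfies \eqref{eq:low} for almost every $x$. By Theorem C, the injective map $h$ sends a set of full measure into a countable set, which is absurd. So $w=0$, and $\|f_n\|\le q_n^{o(1)}$.

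By (B3) and (B4), there are vectors $\hat v_n\in A(0,n)H_\pi$ at bounded distance from $v_n(f)$. By \eqref{eq:pseudo}, the errors $\epsilon_m=\hat v_{m+1}-A_m\hat v_m$ satisfy $|\epsilon_m|\le C\|A_m\|$. Since $\hat v_n$ grows subexponentially, we may sum its unstable part from infinity:
\[
\hat v_n=A(0,n)P_0^s\hat v_0+\sum_{m<n}A(m+1,n)P^s_{m+1}\epsilon_m-\sum_{m\ge n}A(n,m+1)^{-1}P^u_{m+1}\epsilon_m .
\]
By (R), this is bounded along the recurrence times.
\end{proof}

\subsection{Decay of the non-linearity}\label{sec:decay}
For $m\le n$, a function $u$ on $J_m$, and $x\in J_n$, put
\[
\cL_{m,n}u(x)=\sum_ju(x_j)\,D(T^{(m)})^j(x),\qquad x_j=(T^{(m)})^jx,
\]
where the sum runs over the visits of $x$ to $J_m$ before its return to $J_n$. Write $\cL_n=\cL_{0,n}$. These operators are positive, preserve integrals, and satisfy $\cL_{m,n}\cL_{l,m}=\cL_{l,n}$. By the chain rule, $\cL_n\eta=D\log DT^{(n)}$. The next proof is a cone version of the mixing argument of Sinai and Khanin \cite{SK}.

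\begin{proposition}\label{prop:decay}
There are $C,c>0$ such that $|\cL_n\eta|\le Cq_n^{-c}\,\cL_n1$ for all $n$.
\end{proposition}

\begin{proof}
For $x,y$ in the same interval $J_n^a$, let $\delta_n(x,y)=|\int_x^y\cL_n1|\le1$. This is the total length of the images of $[x,y]$ along the tower. Thus $\delta_n(x,y)=\sum_j\delta_m(x_j,y_j)$, and
\begin{equation}\label{eq:dist}
|\log DT^k(x)-\log DT^k(y)|\le\|\eta\|\,\delta_n(x,y),\qquad0\le k\le r_n^a .
\end{equation}
Let $\cK_n(K)$ be the cone of positive functions $u$ on $J_n$ with $|\log u(x)-\log u(y)|\le K\delta_n(x,y)^\beta$ for all such pairs. By \eqref{eq:dist}, $\cL_{m,n}\cK_m(K)\subset\cK_n(K+\|\eta\|)$.

Let $n$ be a recurrence time. Then $\log DT^{(n)}$ and $A(n,n+2)$ are bounded, and all entries of $A(n,n+2)$ are at least $2$. For $x,y\in J_{n+2}^a$, the successive images of $[x,y]$ in $J_n$ have comparable lengths, and each $J_n^b$ contains at least two of them. The function $\cL_n1$ is constant on $J_n^b$ up to a factor $e^{\|\eta\|}$. So each of these images has $\delta_n$-size at most $\rho\,\delta_{n+2}(x,y)$, for a fixed $\rho<1$.

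Fix $K$ with $K':=\rho^\beta K+\|\eta\|<K$. For $m\le n$ and $u\in\cK_m(K)$ we obtain
\begin{equation}\label{eq:cone}
\cL_{m,n+2}u\in\cK_{n+2}(K'),\qquad\sup\cL_{m,n+2}u\le D\inf\cL_{m,n+2}u,
\end{equation}
with $D$ independent of $m,n,u$. For the second bound, note that every point of $J_{n+2}$ visits every $J_n^b$, so $\cL_{m,n+2}u$ is everywhere comparable to $\sup\cL_{m,n}u$.

If two functions $u,u'$ have both properties in \eqref{eq:cone} and the same integral, then $u'/u\le D^2$. Writing $\log(u-\xi u')=\log u+\log(1-\xi u'/u)$, we see that $u-\xi u'\in\cK_{n+2}(K)$ for a fixed small $\xi>0$.

Set $m_0=0$ and $m_j=n_j+2$, where $n_j$ is the first recurrence time not smaller than $m_{j-1}$. For a fixed small $t>0$, the functions $u_0=1\pm t\eta$ lie in $\cK_0(K)$ and have integral $1$. By induction,
\[
u_j:=\frac{\cL_{m_{j-1},m_j}u_{j-1}-\xi\cL_{m_j}1}{1-\xi}
\]
lies in $\cK_{m_j}(K)$, has integral $1$, and satisfies
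\[
\pm t\,\cL_{m_j}\eta=(1-\xi)^j(u_j-\cL_{m_j}1)\ge-(1-\xi)^j\cL_{m_j}1 .
\]
Apply $\cL_{m_j,n}$ to this inequality, with $j$ the largest index such that $m_j\le n$. By (R), $j$ grows at least linearly in $n$.
\end{proof}

\begin{cor}\label{cor:C1}
The map $\bar h$ is a $\cC^1$ diffeomorphism. The function $\psi=\log D\bar h$ satisfies
\begin{equation}\label{eq:coh}
\psi\circ T_0-\psi=f,\qquad Df=(\eta\circ\bar h)\,e^\psi,
\end{equation}
and $\osc_n(Df)\le Cq_n^{1-\nu}$ for some $\nu>0$.
\end{cor}

\begin{proof}
We have $\osc_n(f)\le\int_{J_n}|\cL_n\eta|\le Cq_n^{-c}$, and we may assume $c<\theta_g$. By Proposition~\ref{prop:apriori} and Lemma~\ref{lem:corr}, $\|f_n\|$ decays exponentially. By Lemma~\ref{lem:time} and (GH), $f=\psi\circ T_0-\psi$ with $\psi$ continuous. The measure $e^{-\psi}d\bar h$ is $T_0$-invariant, so it is a multiple of Lebesgue measure. After adding a constant to $\psi$, we get $D\bar h=e^\psi$ and \eqref{eq:coh}.

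The derivatives $DT^k$ are now uniformly bounded, so $\cL_n1\le q_n^{1+o(1)}$. Since $(Df)_n=(\cL_n\eta\circ\bar h)e^\psi$, the last assertion holds for any $\nu<c$.
\end{proof}

\subsection{H\"older estimates}\label{sec:holder}
For a continuous function $\psi$ and points $x,y$, put $\Delta_k=\psi(T_0^ky)-\psi(T_0^kx)$. For $0<\alpha<1$, let $[\psi]_\alpha$ be the smallest $M\le\infty$ such that
\[
|\Delta_0|\le M|x-y|^\alpha\quad\text{for all }x,y,\qquad\text{and}\qquad|\Delta_k-\Delta_0|\le Mk^{1-\alpha}|x-y|
\]
whenever $k\ge1$ and the itineraries of $x$ and $y$ agree in positions $0,\dots,k-1$. In the next two propositions, the constants depend only on $T_0$, the exponents and $M$.

\begin{proposition}[Linear estimate]\label{prop:linear}
Let $0<\alpha<\min\{\nu,\theta_g,1-\theta_2\}$. Let $f$ be piecewise $\cC^1$, with $\partial f=0$ and $\Lambda_\theta(f)=0$ for all $\theta>0$. Suppose that $\|f\|,\|Df\|\le M$ and $\osc_n(Df)\le Mq_n^{1-\nu}$ for all $n$. Then $f=\psi\circ T_0-\psi$ for a continuous $\psi$, unique up to a constant, and $[\psi]_\alpha\le C$.
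\end{proposition}

\begin{proof}
Choose $\alpha<\alpha''<\alpha'<\min\{\nu,\theta_g,1-\theta_2\}$. By (B2), $Df$ has zero mean. Apply Lemma~\ref{lem:corr} to $Df$ with $s=1-\alpha'>\theta_2$. No correction is needed, so $\|(Df)_n\|\le q_n^{1-\alpha'+o(1)}$. By Lemma~\ref{lem:time},
\begin{equation}\label{eq:SDf}
\|S_kDf\|\le C|k|^{1-\alpha''} .
\end{equation}
Integrating over $I_n^a$ gives $\osc_n(f)\le q_n^{-\alpha'+o(1)}$. Since $\alpha'<\theta_g$, Lemma~\ref{lem:corr} applied to $f$ gives $\|f_n\|\le q_n^{-\alpha'+o(1)}$. By Lemma~\ref{lem:time} and (GH), $\psi$ exists. It is unique up to a constant by minimality.

We have $\Delta_k-\Delta_0=\int_x^yS_kDf$, so \eqref{eq:SDf} gives the second inequality in the definition of $[\psi]_\alpha$. By Lemma~\ref{lem:time} and the density of orbits, the oscillation of $\psi$ on $I_n$ is at most $Cq_n^{-\alpha''}$. By \eqref{eq:SDf} and \eqref{eq:sizes}, its oscillation on any floor of level $n$ is then at most $q_n^{-\alpha''+o(1)}$.

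Given nearby points $x\ne y$, take the largest $n$ for which all floors of level $n$ have length at least $|x-y|$. Then $|x-y|=q_n^{-1+o(1)}$, and $[x,y]$ lies in the closures of two adjacent floors. Hence $|\Delta_0|\le C|x-y|^\alpha$.
\end{proof}

\begin{proposition}[Gain of regularity]\label{prop:gain}
Let $0<\alpha<\min\{\beta,1-\theta_2\}$ and $\nu<\min\{\beta,2\alpha-\alpha^2\}$. Suppose that $\|\psi\|,[\psi]_\alpha\le M$, that $\zeta$ is piecewise $\beta$-H\"older with norm at most $M$, and that $u=\zeta e^\psi$ has zero mean. Then $\osc_n(u)\le Cq_n^{1-\nu}$.
\end{proposition}

\begin{proof}
Since $u$ is piecewise $\alpha$-H\"older, $\osc_n(u)\le q_n^{1-\alpha+o(1)}$. As $1-\alpha>\theta_2$ and $\int u=0$, Lemmas~\ref{lem:corr} and~\ref{lem:time} give $\|S_ku\|\le C_\eps k^{1-\alpha+\eps}$ for $k\geq1$.

Let $x,y\in I_n^a$, and let $x_k,y_k$ be their iterates under $T_0$. Then
\[
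u_n(y)-u_n(x)=\sum_{k<r_n^a}\big(\zeta(y_k)-\zeta(x_k)\big)e^{\psi(y_k)}+\sum_{k<r_n^a}u(x_k)\big(e^{\Delta_k}-1\big).
\]
The first sum is at most $q_n^{1-\beta+o(1)}$. Cut the second into $q_n^{\alpha+o(1)}$ blocks of length at most $m=\lceil q_n^{1-\alpha}\rceil$. In each block, replace $\Delta_k$ by its initial value. This causes an error of at most $Cm\cdot m^{1-\alpha}|I_n|$. What remains is a Birkhoff sum of $u$ multiplied by $O(|I_n|^\alpha)$, so it is at most $C_\eps m^{1-\alpha+\eps}|I_n|^\alpha$.

Both $m|I_n|$ and $|I_n|^\alpha$ equal $q_n^{-\alpha+o(1)}$. Adding up the blocks, the second sum is at most
\[
m^{1-\alpha}q_n^{o(1)}=q_n^{1-(2\alpha-\alpha^2)+o(1)} .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem A]
Let $\psi=\log D\bar h$, and let $\bar\alpha$ be the supremum of the $\alpha<\alpha_*(\beta)$ with $[\psi]_\alpha<\infty$. By Corollary~\ref{cor:C1} and Propositions~\ref{prop:apriori} and~\ref{prop:linear}, $\bar\alpha>0$. The function $\zeta=\eta\circ\bar h$ is piecewise $\beta$-H\"older, and $Df=\zeta e^\psi$ has zero mean. Applying Proposition~\ref{prop:gain} and then Proposition~\ref{prop:linear}, we get
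\[
\bar\alpha\ge\min\{\alpha_*(\beta),\,2\bar\alpha-\bar\alpha^2\}.
\]
Since $2t-t^2>t$ for $0<t<1$, this forces $\bar\alpha=\alpha_*(\beta)$. So $\bar h$, and hence $h$, is $\cC^{1+\alpha}$ for all $\alpha<\alpha_*(\beta)$.
\end{proof}

\section{Optimality and deduction of the other results}

\subsection{Proof of Theorem B}
For a continuous function $\psi$ on $[0,1]$, put
\[
\bar h_\psi(x)=\int_0^xe^\psi\Big/\int_0^1e^\psi,\qquad T_\psi=\bar h_\psi\circ T_0\circ\bar h_\psi^{-1}.
\]
Then $\log DT_\psi\circ\bar h_\psi=\psi\circ T_0-\psi$, so $T_\psi$ has vanishing boundary by (B1). Its conjugacy is $\cC^{1+\alpha}$ if and only if $\psi$ is $\alpha$-H\"older. In that case
\begin{equation}\label{eq:necessary}
\|(\psi\circ T_0-\psi)_n\|=\|\psi\circ T_0^{(n)}-\psi\|\le C|I_n|^\alpha .
\end{equation}
There is nothing to prove in (i) if $\alpha_*(\beta)=1$. We treat the three terms of the minimum in turn.

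\topic{The exponent $\theta_g$, and part {\rm(ii)}.} Let $g\ge2$. By Lemma~\ref{lem:time} and (GH), each $w^{-\theta_j}$ equals $\psi_j\circ T_0-\psi_j$ with $\psi_j$ continuous, and $T_{\psi_j}$ is affine. Suppose that all the $\psi_j$ are $\theta_g$-H\"older. Since $\lambda_n\in\Delta_*$ for $n\ge1$, the lengths $|I_n^a|$ are comparable to each other, so $|I_n|\le C/\|A(0,n)\|$. By \eqref{eq:necessary}, the norm of $A(1,n)$ on a $g$-dimensional subspace of $H$ is at most $Cs_1^{-\theta_g}$, where the $s_j$ are the singular values of $A(1,n)|_H$. This norm is at least $s_{g+1}=1/s_g$. Hence
\[
X_n=\log s_g-\theta_g\log s_1
\]
is bounded below. By (P2), however, $X_n/\sqrt n$ converges in law to a non-degenerate centred Gaussian. The event $\inf X_n=-\infty$ therefore has probability at least $1/2$. It is shift-invariant, so it has probability one. Thus, for almost every $T_0$, some $\psi_j$ is not $\theta_g$-H\"older. This proves (ii), and it proves (i) when $\alpha_*(\beta)=\theta_g$.

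\topic{The exponent $\beta<1$.} Let $\mathcal X$ be the Banach space of $\beta$-H\"older functions $\psi$ for which $\psi\circ T_0-\psi$ is piecewise $\cC^{1+\beta}$, with the sum of the two norms. For $\psi\in\mathcal X$, the map $T_\psi$ is of class $\cC^{2+\beta}$.

Take a tower of level $n$, of height $r$ and width $l$. Define $\psi_n$ on its $k$-th floor to be $\min\{k,r-1-k\}/r$ times a fixed smooth bump function, rescaled to that floor. Set $\psi_n=0$ on the other towers. On each floor, $\psi_n\circ T_0-\psi_n$ is a multiple of the bump with coefficient at most $1/r$. So
\[
\|\psi_n\|_{\mathcal X}\le C(l^{-\beta}+r^{-1}l^{-1-\beta})=q_n^{\beta+o(1)},\qquad\|\psi_n\|_{\cC^\alpha}\ge cl^{-\alpha}=q_n^{\alpha+o(1)} .
\]
For $\beta<\alpha\leq1$, the closed sets $\{\|\psi\|_{\cC^\alpha}\le M\}$ therefore have empty interior in $\mathcal X$. By Baire's theorem, some $\psi\in\mathcal X$ is not $\alpha$-H\"older for any $\alpha>\beta$.

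\topic{The exponent $1-\theta_2$.} It remains to treat the case where $g\ge2$ and $1-\theta_2<\theta_g$. Choose $\alpha$ and $\nu$ with
\[
\alpha<1-\theta_2<\nu<2\alpha-\alpha^2 .
\]
The set $\mathcal B=\{\psi:\psi(0)=0,\ [\psi]_\alpha\le1\}$ is convex, and compact in the supremum norm. For $\psi\in\mathcal B$, put
\[
\zeta_\psi=w^{\theta_2}-\int w^{\theta_2}\,d\bar h_\psi,\qquad u_\psi=\zeta_\psi\,D\bar h_\psi .
\]
The function $\zeta_\psi$ is piecewise constant and $u_\psi$ has zero mean. By Proposition~\ref{prop:gain} with $\beta=1$, we have $\osc_n(u_\psi)\le Cq_n^{1-\nu}$ uniformly on $\mathcal B$.

The function $\zeta_\psi\bar h_\psi$ has derivative $u_\psi$. By (B2) and (B3), we can cancel its boundary by subtracting a vector which depends linearly on that boundary. We then subtract the correction of Lemma~\ref{lem:corr} with $s=0$, which lies in $H_\pi$. The result is a function $f_\psi$ which satisfies the assumptions of Proposition~\ref{prop:linear} uniformly, and which depends continuously on $\psi$ in the supremum norm. Let $\Psi(\psi)$ be the solution given by that proposition which vanishes at $0$. Then $[\Psi(\psi)]_\alpha\le C_0$. By compactness and uniqueness of the solution, $\Psi$ is continuous.

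For $0<t\le1/C_0$, Schauder's theorem gives $\psi_t\in\mathcal B$ with $\psi_t=t\Psi(\psi_t)$. Thus $\log DT_{\psi_t}\circ\bar h_{\psi_t}=tf_{\psi_t}$. It follows that $\log DT_{\psi_t}$ is affine on each interval, so $T_{\psi_t}$ has analytic branches.

As $t\to0$, we have $\psi_t\to0$ and $u_{\psi_t}\to w^{\theta_2}$ uniformly. Since $1-\nu<\theta_2$, Lemma~\ref{lem:corr} gives $\Lambda_{\theta_2}(u_{\psi_t})\to1$, while $\Lambda_1(u_{\psi_t})=0$. Fix a small $t$. Then $|v_n(u_{\psi_t})|=q_n^{\theta_2+o(1)}$. The entries of this vector are the mean slopes of $(f_{\psi_t})_n$ on the intervals $I_n^a$, so
\[
\osc_n(f_{\psi_t})\ge q_n^{\theta_2-1+o(1)} .
\]
By \eqref{eq:necessary}, $\psi_t$ is not H\"older of any exponent larger than $1-\theta_2$. \qed

\subsection{Wandering intervals}

\begin{proof}[Proof of Corollary~\ref{cor:wandering}]
Let $w$ be the log-slope vector of $T$, and let $h$ be the monotone semi-conjugacy. Unless $h(x)$ belongs to a certain countable set, coming from the orbits of the endpoints of the intervals, $x$ and $h(x)$ have the same itinerary. Then $\log DT^k(x)=S_kw(h(x))$ for all $k$. By \eqref{eq:BC} and Theorem C, $h$ maps a set of full Lebesgue measure into a countable set. The fibres of $h$ are points or intervals, so the interiors of the non-trivial fibres have full measure. Since $T_0$ is minimal, these fibres contain wandering intervals.
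\end{proof}

\end{document}
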